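\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\PVS}{PVS}
\DeclareMathOperator{\supp}{supp}

\title{Lagarias' Theorem and Approximate Lattices in Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in any locally compact second countable group, a subset $X$ of finite co-volume with $X^{-1}X$ uniformly discrete is commensurable to an approximate lattice. Arithmeticity of approximate lattices in semi-simple groups therefore needs no approximate subgroup hypothesis.
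\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a locally compact second countable group, and write $|\cdot|$ for a left Haar measure. A symmetric subset $\Lambda \ni e$ is an \emph{approximate subgroup} if finitely many translates of $\Lambda$ cover $\Lambda^2$ \cite{Tao}. A subset $X$ is \emph{uniformly discrete} if $e$ is isolated in $X^{-1}X$. It has \emph{finite co-volume} if $X\cF=G$ for a Borel set $\cF$ with $|\cF|<\infty$, and it is \emph{relatively dense} if $\cF$ can be taken compact. An \emph{approximate lattice} is a uniformly discrete approximate subgroup of finite co-volume \cite{BH,Hru}.

The basic examples are Meyer's \emph{model sets}. One takes a lattice $\Gamma\subset G\times H$ that projects injectively to $G$ and densely to the locally compact group $H$, together with a compact symmetric neighbourhood $W$ of the identity in $H$, and projects $\Gamma\cap(G\times W)$ to $G$. In $\R^n$ every approximate lattice is commensurable to a model set \cite{Meyer}. Lagarias discovered that the algebraic hypothesis behind this result follows from a metric one.

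\begin{theorem*}[Lagarias \cite{Lag}]
If $X\subset\R^n$ is relatively dense and $X-X$ is uniformly discrete, then $X-X\subset X+F$ for a finite set $F$.
\end{theorem*}

Meyer's theorem is now well understood in non-commutative groups. Let $\cC(G)$ be the Chabauty space of closed subsets of $G$, and call a probability measure on it \emph{proper} if it does not charge $\emptyset$. A \emph{$\star$-approximate lattice} is a uniformly discrete approximate subgroup $\Lambda$ for which some proper $G$-invariant probability measure is carried by $\{X : X^{-1}X\subset\Lambda^2\}$. The main theorem of Machado's paper \cite{M1} says that $\star$-approximate lattices are arithmetic model sets, up to commensurability, when $G$ is semi-simple with factors of higher rank. Hrushovski \cite{Hru} classified all approximate lattices of semi-simple groups, in every rank, and constructed approximate lattices in other groups that are not commensurable to model sets. Machado then treated linear groups \cite{M4}, and proved that in any $G$ the eighth power of a $\star$-approximate lattice contains a model set \cite{M3}.

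All of these results start from an approximate subgroup. In \cite{M1} that hypothesis is derived from an invariant measure and uniform discreteness of $(X^{-1}X)^3$, and it is suggested there that the exponent $1$ might suffice, as it does for Lagarias.

\begin{question}\label{Q}
Suppose that $X\subset G$ has finite co-volume, or is typical for a proper invariant measure, and that $X^{-1}X$ is uniformly discrete. Do finitely many translates of an approximate lattice cover $X$?
\end{question}

The closest earlier work is \cite{M2}, which follows Konieczny's combinatorial treatment of $\R^n$ \cite{Kon}. It gives a positive answer for unimodular amenable groups. It also treats simple groups of rank at least $2$, assuming both an invariant measure and uniform discreteness of $XX^{-1}$. Without these two assumptions the problem is left open there even for such simple groups \cite[Question 1]{M2}.

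We answer Question \ref{Q} affirmatively for every $G$. In semi-simple groups the answer combines with Hrushovski's classification as follows.

\begin{theorem}\label{T:arith}
Let $G$ be a finite product of non-compact adjoint simple groups over local fields of characteristic $0$, of arbitrary ranks. Let $X\subset G$ have finite co-volume, with $X^{-1}X$ uniformly discrete. Then there is a product $\Lambda$ of lattices and arithmetic approximate lattices of subproducts of $G$, and a finite set $F$, such that
$$X\subset\Lambda F\quad\text{and}\quad \Lambda\subset XF.$$
\end{theorem}

An \emph{arithmetic approximate lattice} is a model set obtained from an $S$-arithmetic lattice by using some of the places as the group $H$. The sets $\mathbb{G}'(\PVS(K))$ of \cite{M1}, made of matrices built from Pisot numbers, are examples.

Our main theorem needs less than uniform discreteness. Say that $A\subset G$ is \emph{translation bounded} if
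$$\|A\|_K:=\sup_{g\in G}\#(A\cap gK)<\infty$$
for every compact set $K$.

\begin{theorem}\label{T:main}
Let $G$ be a locally compact second countable group and let $X\subset G$ satisfy $X\cF=G$ with $|\cF|<\infty$. The following are equivalent:
\begin{enumerate}
\item $X^{-1}X$ is translation bounded;
\item there are an approximate lattice $\Lambda$ and finite sets $F,F'$ with $X\subset \Lambda F$ and $\Lambda\subset XF'$.
\end{enumerate}
When they hold, given a compact symmetric neighbourhood $V$ of the identity, one can take $\Lambda\subset(XX^{-1})^2$ and $F\subset X$ with
$$\#F\leq \|X^{-1}X\|_V\,|\cF|/|V|.$$
\end{theorem}

The bound on $\#F$ is linear, where \cite{M2} has a cubic bound in the amenable case and none in the simple case. In general $F$ can be neither removed nor moved to the left of $\Lambda$ (Section \ref{S:disc}).

An invariant measure upgrades the approximate lattice to a model set. The next theorem gives the model set structure of \cite{M1} and \cite{M3} with no hypothesis on the group and no approximate subgroup hypothesis.

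\begin{theorem}\label{T:model}
Let $G$ be a locally compact second countable group and let $\nu$ be a proper ergodic $G$-invariant probability measure on $\cC(G)$. Suppose that $R\subset G$ is translation bounded and that $X^{-1}X\subset R$ for $\nu$-almost every $X$. Then there are a model set $M\subset R^2$ and a finite set $F$ such that each $X\in\supp\nu$ is contained in $gMF$ for some $g\in G$.
\end{theorem}

One cannot replace $R^2$ by $R$, even for $G=\Z$. Taking $R=\Lambda^2$ halves the exponent of \cite{M3}.

\begin{corollary}\label{C:four}
If $\Lambda$ is a $\star$-approximate lattice, then $\Lambda^4$ contains a model set commensurable to $\Lambda$.
\end{corollary}

The method also settles a comparison between definitions. A uniformly discrete approximate subgroup $\Lambda$ is a \emph{BH-approximate lattice} \cite{BH} if the orbit closure $\overline{G\cdot\Lambda}\subset\cC(G)$ carries a proper $\mu$-stationary probability measure for every absolutely continuous probability measure $\mu$ whose support generates $G$ as a semi-group. By \cite[Thm 1.1]{M3}, approximate lattices are BH-approximate lattices. In the other direction, that theorem only places a BH-approximate lattice inside an approximate lattice of a closed subgroup.

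\begin{theorem}\label{T:BH}
Every BH-approximate lattice has finite co-volume. Hence BH-approximate lattices and approximate lattices are the same.
\end{theorem}

Let us describe the proof of Theorem \ref{T:main}. As in Tao's work on small doubling \cite{Tao} and in \cite{M2}, the approximate lattice is generated by elements $\gamma$ for which $X\cap\gamma X$ is large. Since F\o lner sets are not available, we measure size with a density $d$ coming from a symmetric random walk. Such densities were used to study product sets in countable groups by Bj\"orklund and Fish \cite{BF}. The difficulty is that $d$ is not invariant, so $X$ and $\gamma X$ may overlap near one part of the Poisson boundary and be disjoint elsewhere. We overcome this with the inequality
$$d(A^{-1}B)\gtrsim d(A)\,\sup_{g\in G}d(gB)$$
of Proposition \ref{P:product}, which plays the part that double ergodicity \cite{Kai} plays in bounded cohomology. It shows that once $X$ and $\gamma X$ overlap, a finite set of right translates of $X$ covers most of $\gamma X$ \emph{in every direction}, uniformly in $\gamma$ (Proposition \ref{P:tight}). This property is stable under products, and that yields an approximate subgroup. Theorem \ref{T:model} then follows from a minimal idempotent argument in the style of de Leeuw and Glicksberg \cite{dLG}.

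\section{Harmonic Densities and Ample Subsets}

\subsection{Definition and First Properties}
Fix a compact symmetric neighbourhood $V$ of $e$ and write $\|A\|=\|A\|_V$. The modular function $\Delta$ is normalised by $|Bg|=\Delta(g)|B|$.

Translation bounded sets are countable and closed. Their class is stable under finite unions and under left and right translations, and it contains the uniformly discrete sets. If $A^{-1}A$ is \emph{locally finite}, meaning that it meets compact sets in finite sets, then $A$ is uniformly discrete. If $X^{-1}X$ is translation bounded, then so is $X\subset xX^{-1}X$, where $x\in X$. All powers of a uniformly discrete approximate subgroup are translation bounded.

\begin{lemma}\label{L:comm}
If $S$ has finite co-volume and $S^{-1}T$ is translation bounded, then $T\subset SF$ for a finite set $F$.
\end{lemma}

\begin{proof}
Let $S\cF=G$ and $D=S^{-1}T$. We have
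$$\int_V\#\{\delta\in D:\delta k\in\cF\}\,dk=\sum_{\delta\in D}|\cF\cap\delta V|\leq\|D\|\,|\cF|.$$
So $F=\{\delta\in D:\delta k\in\cF\}$ is finite for some $k$. Given $t\in T$, there is $s\in S$ with $tk\in s\cF$, and then $s^{-1}t\in F$.
\end{proof}

\subsubsection{A random walk}
For $f\geq0$ and a countable set $A$ we write $f[A]=\sum_{a\in A}f(a)$.

\begin{lemma}\label{L:mu}
There is a symmetric probability measure $\mu$ on $G$ whose convolution powers $\mu^{*n}$ have continuous positive densities $u_n$ with the following properties.
\begin{enumerate}
\item $u_n[A]\leq\|A\|/|V|$ for every translation bounded set $A$.
\item There is a locally bounded function $c:G\to[1,\infty)$, with $c(k)=c(k^{-1})$ and $c(k)\to1$ as $k\to e$, such that for all $n,g,k$,
$$u_n(kg)\leq c(k)u_n(g)\quad\text{and}\quad u_n(gk)\leq c(k)u_n(g).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the normalised Haar measure on $V$, let $\check\sigma$ be its image under inversion, and put $\psi=\check\sigma*\sigma$. This is a symmetric probability measure with a continuous compactly supported density. Take a symmetric probability measure $w$ equivalent to Haar measure, and set
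$$\mu_0=\sum_{j\geq1}2^{-j}w^{*j},\qquad \mu=\psi*\mu_0*\psi.$$
Then $u_n(g)=|V|^{-1}\int_{gV}f_n$ for a probability density $f_n$ that is positive almost everywhere. This gives continuity, positivity and (1).

The density of $\psi*w$ is continuous and positive. Hence $|\delta_k*\psi-\psi|\leq\epsilon(k)\,\psi*w$, where $\epsilon$ is locally bounded and tends to $0$ at $e$. Since $w*\mu_0\leq2\mu_0$, we get $\delta_k*\mu^{*n}\leq(1+2\epsilon(k))\mu^{*n}$. Inversion gives the same bound for $\mu^{*n}*\delta_{k^{-1}}$. Passing to densities, and absorbing $\Delta(k)^{\pm1}$ into $c$, proves (2).
\end{proof}

We fix $\mu$ and write $c_K=\sup_Kc$. The identity $u_{n+m}=u_n*u_m$ holds everywhere, since both sides are continuous. Symmetry of $\mu$ reads $u_n(g^{-1})=\Delta(g)u_n(g)$.

\subsubsection{Densities}
Put $Q_N=\frac1N\sum_{n=1}^Nu_n$ and fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$. For $A$ translation bounded and $B$ Borel define
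$$d(A)=\lim_{N\to\omega}Q_N[A],\qquad d^*(A)=\sup_{g\in G}d(gA),\qquad \m(B)=\lim_{N\to\omega}\int_BQ_N.$$
Both $d$ and $\m$ are finitely additive, while $d^*$ is subadditive and invariant under left translations. A bounded Borel function $h$ is \emph{harmonic} if $h(g)=\int h(gk)\,d\mu(k)$ for all $g$. By Lemma \ref{L:mu}, a non-negative harmonic function satisfies $h(gk)\leq c(k)h(g)$.

\begin{lemma}\label{L:basic}
Let $A$ be translation bounded, $B$ Borel and $K$ compact.
\begin{enumerate}
\item $d(kA)$ and $d(Ak)$ are at most $c(k)d(A)$.
\item $\m(AK)\leq c_K|K|\,d(A)$ and $d(A)\leq c_V\|A\|\,\m(AV)/|V|$.
\item $\lim_{N\to\omega}(Q_N*u_m)[A]=d(A)$ for every $m$.
\item The functions $g\mapsto d(g^{-1}A)$ and $g\mapsto\m(g^{-1}B)$ are bounded, continuous and harmonic. The limits defining them are locally uniform in $g$.
\item If $G$ is unimodular, then $Q_N[A^{-1}]=Q_N[A]$.
\end{enumerate}
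\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{L:mu}(2). For (2), use
$$\int_{aK}Q_N\leq c_K|K|Q_N(a),\qquad Q_N(a)\leq c_V|V|^{-1}\int_{aV}Q_N,$$
and note that the sets $aV$, $a\in A$, cover each point at most $\|A\|$ times. The difference $Q_N*u_m-Q_N$ is $1/N$ times a signed sum of $2m$ of the functions $u_n$, so (3) follows from Lemma \ref{L:mu}(1).

For (4), let $h_N(g)$ be $Q_N[g^{-1}A]$ or $\int_{g^{-1}B}Q_N$. These functions are uniformly bounded and satisfy $h_N(gk)\leq c(k)h_N(g)$. They are thus equicontinuous and converge locally uniformly along $\omega$. As $u_1*Q_N-Q_N=(u_{N+1}-u_1)/N$, we have $\int h_N(gk)\,d\mu(k)-h_N(g)=O(1/N)$, and the limit is harmonic. Part (5) is the symmetry of $\mu$.
\end{proof}

The next lemma is a minimum principle. Its constant does not depend on $K$, and this is what will make our estimates uniform over all directions.

\begin{lemma}\label{L:min}
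Let $h\geq0$ be bounded and harmonic, with $h\geq\beta\geq0$ on a countable set $S$. Then $h(g)\geq\beta\,\m(g^{-1}SK)$ for every $g\in G$ and every compact set $K$.
\end{lemma}

\begin{proof}
Let $g_n=g\xi_1\cdots\xi_n$, where the $\xi_i$ are independent with law $\mu$. The bounded martingale $h(g_n)$ converges almost surely to some $L\geq0$, and $\mathbb{E}L=h(g)$. Let $\mathcal{E}$ be the event that $g_n\in SK$ infinitely often. Then
$$\mathbb{P}(\mathcal{E})\geq\limsup_n\mathbb{P}(g_n\in SK)\geq\m(g^{-1}SK).$$
Fix $\theta>1$ and an open neighbourhood $U$ of $e$ on which $c\leq\theta$. Whenever $g_n\in SK$, the conditional probability that $g_{n+1}\in SU$ is at least $\mu(U)/c_K$. By L\'evy's conditional Borel--Cantelli lemma, almost surely on $\mathcal{E}$ the walk visits $SU$ infinitely often. Since $h\geq\beta/\theta$ on $SU$, we get $L\geq\beta/\theta$ almost surely on $\mathcal{E}$. Let $\theta\to1$.
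\end{proof}

\subsection{Ample Subsets}
The two largeness hypotheses of Question \ref{Q} have a common consequence.

\begin{definition}
A closed set $X\subset G$ is \emph{ample} if for every $\eta>0$ there is a compact set $K$ such that $\m(G\setminus gXK)\leq\eta$ for all $g\in G$. A family of closed sets is \emph{uniformly ample} if $K$ can be chosen independently of the member of the family.
\end{definition}

If $X$ is ample and translation bounded, Lemma \ref{L:basic}(2) gives
$$\alpha(X):=\inf_{g\in G}d(gX)>0.$$

\begin{lemma}\label{L:near}
Let $\mathcal{P}$ be uniformly ample and let $r,\eta>0$. There is a compact set $K$ such that $d^*(A\setminus PK)\leq\eta$ whenever $P\in\mathcal{P}$ and $\|A\|\leq r$.
\end{lemma}

\begin{proof}
For $K=K_0V$ we have $(A\setminus PK)V\subset G\setminus PK_0$. Apply Lemma \ref{L:basic}(2) to the left translates of $A\setminus PK$, with $K_0$ large.
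\end{proof}

\begin{lemma}\label{L:covol}
If $X$ has finite co-volume and $X^{-1}X$ is translation bounded, then $G$ is unimodular and $X$ is ample.
\end{lemma}

\begin{proof}
After a left translation we may assume $e\in X\subset R:=X^{-1}X$. Let $X\cF=G$ and $\rho=\|R\|/|V|$. Since $R\cF=G$ and $R=R^{-1}$,
$$\Delta(g)|V|=|Vg|\leq\int_\cF\#(R\cap Vgk^{-1})\,dk=\int_\cF\#(R\cap kg^{-1}V)\,dk\leq\|R\|\,|\cF|.$$
So $\Delta$ is bounded, hence trivial. Consequently
\begin{equation}\label{E:right}
Q_N[Rk]=Q_N[k^{-1}R]\leq\rho\qquad\text{for all }k\in G.
\end{equation}

For $K$ compact put $f_K(g)=\m(G\setminus g^{-1}XK)$. If $x\in X$, then $G\setminus x^{-1}XK\subset R(\cF\setminus K)$, and \eqref{E:right} gives $f_K(x)\leq\rho|\cF\setminus K|$. Given $\eta\in(0,1)$, choose $K$ with $\rho|\cF\setminus K|\leq\eta$. Lemma \ref{L:min}, applied to $1-f_K$ and $S=X$, shows that
$$1-f_K(g)\geq(1-\eta)(1-f_{K'}(g))$$
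for all $g$ and all compact $K'$. For fixed $g$ we have $f_{K'}(g)\leq c(g)f_{K'}(e)\leq c(g)\rho|\cF\setminus K'|$, which is arbitrarily small. Hence $f_K\leq\eta$ everywhere.
\end{proof}

\begin{lemma}\label{L:stat}
Let $\nu$ be a proper $\mu$-stationary probability measure on $\cC(G)$. Then $\nu$-almost every $X$ is ample. If $\nu$ is invariant and ergodic, then $\nu$-almost every $X$ belongs to a single uniformly ample family that is stable under left translations.
\end{lemma}

\begin{proof}
The Markov operator $\Pi\phi(X)=\int\phi(t^{-1}X)\,d\mu(t)$ preserves $\nu$. For $K$ compact, let $\phi_K$ be the indicator function of $\{X:X\cap K^{-1}=\emptyset\}$. Then
$$\int_{G\setminus XK}Q_N=\frac1N\sum_{n=1}^N\Pi^n\phi_K(X).$$
By Hopf's ergodic theorem this converges almost everywhere to a function $\bar\phi_K$ with $\Pi\bar\phi_K=\bar\phi_K$ and $\int\bar\phi_K\,d\nu=\int\phi_K\,d\nu$. Expanding the square shows that
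$$\iint|\bar\phi_K(t^{-1}X)-\bar\phi_K(X)|^2\,d\mu(t)\,d\nu(X)=0.$$
So for almost every $X$, the equality $\m(G\setminus t^{-1}XK)=\bar\phi_K(X)$ holds for almost every $t$. By continuity it holds for every $t$.

Along an exhaustion $(K_j)$ of $G$, the functions $\bar\phi_{K_j}$ decrease and their integrals tend to $\nu(\{\emptyset\})=0$. This proves the first claim. In the ergodic invariant case each $\bar\phi_{K_j}$ is almost everywhere constant, which proves the second.
\end{proof}

\begin{lemma}\label{L:unimod}
If $G$ contains an ample set $X$ with $X^{-1}X$ translation bounded, then $G$ is unimodular.
\end{lemma}

\begin{proof}
We may assume $X\subset R:=X^{-1}X$. Choose $K$ compact with $\m(RK)\geq3/4$, and let $R_L=R\cap\{\Delta>L\}$. From $u_n(r^{-1})=\Delta(r)u_n(r)$ we get $u_n[R_L]\leq u_n[R]/L$. By Lemma \ref{L:basic}(2), $\m(R_LK)\leq1/8$ for $L$ large. Therefore $\m(\{\Delta\leq L'\})\geq5/8$ for some $L'$. If $\Delta$ were non-trivial, $\log\Delta$ would send our walk to a symmetric non-degenerate random walk on $\R$. The probability that such a walk lies in a given bounded interval tends to $0$, so $\m(\{\Delta\leq L'\})\leq 1/2$. This is a contradiction.
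\end{proof}

\subsection{A Criterion for Finite Co-volume}
The set $B$ in the following proof is the usual approximate fundamental domain \cite{Hru,M1}.

\begin{lemma}\label{L:crit}
Suppose that $G$ is unimodular. Let $S\ni e$ be symmetric, with $S^2$ locally finite and $\alpha:=\inf_gd(gS)>0$. Then $S^2$ has finite co-volume.
\end{lemma}

\begin{proof}
Take an open neighbourhood $U$ of $e$ with $UU^{-1}\cap S^2=\{e\}$, and write $G=\bigcup_nUg_n$. Put $B_n=Ug_n\setminus\bigcup_{m<n}S^2B_m$ and $B=\bigcup_nB_n$. Then $S^2B=G$, and the sets $Sb$, $b\in B$, are pairwise disjoint. For $B'\subset B$ compact,
$$1\geq\int_{SB'}Q_N=\int_{B'}Q_N[Sb]\,db=\int_{B'}Q_N[b^{-1}S]\,db.$$
By Lemma \ref{L:basic}(4), the limit of the right-hand side along $\omega$ is at least $\alpha|B'|$. Thus $|B|\leq1/\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:BH}]
Let $\Lambda$ be a BH-approximate lattice. By Lemma \ref{L:stat}, its orbit closure contains an ample set $X$, and $X^{-1}X\subset\Lambda^2$. So $G$ is unimodular by Lemma \ref{L:unimod}. As $X$ lies in a left translate of $\Lambda^2$, we have $\inf_gd(g\Lambda^2)\geq\alpha(X)>0$. By Lemma \ref{L:crit}, $\Lambda^4$ has finite co-volume. Finitely many right translates of $\Lambda$ cover $\Lambda^4$, so $\Lambda$ has finite co-volume too. The converse implication is \cite[Thm 1.1(3)]{M3}.
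\end{proof}

\section{Product Sets and Tightness}

In this section $G$ is unimodular.

\subsection{Two Inequalities for Product Sets}

\begin{proposition}\label{P:product}
Let $R$ be symmetric and translation bounded, and put $C=c_V^2\|R\|/|V|$. Let $A\subset R$, and let $B$ and $E$ be translation bounded sets with $A^{-1}B\subset E$. Then
\begin{enumerate}
\item $d(A)\,u_m[B]\leq C\,d(E)$ for every $m\geq1$;
\item $d(A)\,d^*(B)\leq C\,d(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Grouping the pairs $(a,b)\in A\times B$ according to $v=a^{-1}b$, we find
$$Q_N[A]\,u_m[B]\leq\sum_{v\in E}\sum_{a\in A}Q_N(a^{-1})u_m(av).$$
By Lemma \ref{L:mu}(2), each term satisfies
$$Q_N(a^{-1})u_m(av)\leq\frac{c_V^2}{|V|}\int_{a^{-1}V}Q_N(t)u_m(t^{-1}v)\,dt.$$
Since $A^{-1}\subset R$, the sets $a^{-1}V$ cover each point at most $\|R\|$ times. So the inner sum is at most $C(Q_N*u_m)(v)$. Sum over $v$ and use Lemma \ref{L:basic}(3).

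(2) Fix $s\in G$ and consider the harmonic function $h(g)=d(g^{-1}E)$. For $a\in A$ we have $aE\supset B$, and so $h(a^{-1}s)\geq d(s^{-1}B)$. Apply Lemma \ref{L:min} with $S=A^{-1}s$ and $K=s^{-1}V$ to obtain
$$d(E)=h(e)\geq d(s^{-1}B)\,\m(A^{-1}V).$$
By Lemma \ref{L:basic}, $d(A)=d(A^{-1})\leq C\,\m(A^{-1}V)$. Take the supremum over $s$.
\end{proof}

\subsection{Tight Collections}

\begin{definition}
A collection $\mathcal{Q}$ of pairs of translation bounded sets is \emph{tight} if for every $\eta>0$ there is a finite set $F$ such that
$$d^*(A\setminus BF)\leq\eta\qquad\text{for all }(A,B)\in\mathcal{Q}.$$
A subset $\Sigma\subset G$ is \emph{$X$-tight} if $\{(\gamma X,X):\gamma\in\Sigma\}$ is tight.
\end{definition}

A finite union of tight collections is tight. A tight collection remains tight if we add to it all the left translates $(gA,gB)$ of its pairs.

\begin{lemma}\label{L:compose}
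If $\mathcal{Q}$ and $\mathcal{Q}'$ are tight, then so is the collection of pairs $(A,D)$ such that $(A,B)\in\mathcal{Q}$ and $(B,D)\in\mathcal{Q}'$ for some $B$. In particular, a product of two $X$-tight sets is $X$-tight.
\end{lemma}

\begin{proof}
Choose $F$ for $\mathcal{Q}$ with error $\eta/2$. Then choose $F'$ for $\mathcal{Q}'$ with an error $\eta'$ such that $\eta'\sum_{f\in F}c(f)\leq\eta/2$. We have
$$A\setminus DF'F\subset(A\setminus BF)\cup(B\setminus DF')F,$$
so $d^*(A\setminus DF'F)\leq\eta$ by Lemma \ref{L:basic}(1). For the last claim, compose $(\gamma\gamma'X,\gamma X)$ with $(\gamma X,X)$.
\end{proof}

\begin{lemma}\label{L:locfin}
Let $X$ be ample, with $R=X^{-1}X$ translation bounded. If $\Sigma$ is $X$-tight, then $\Sigma^n$ is locally finite for every $n$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:compose} it is enough to treat $n=1$. Choose a finite set $F$ with $d(\gamma X\setminus XF)\leq\alpha(X)/2$ for all $\gamma\in\Sigma$. Then $d(\gamma X\cap XF)\geq\alpha(X)/2$ for all $\gamma\in\Sigma$.

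Let $K$ be compact and fix $x_0\in X$. Since $X\subset x_0R$ and $R$ is symmetric, $\#(X\cap Kg)\leq r:=\|R\|_{K^{-1}x_0}$ for all $g$. For any finite set $T\subset\Sigma\cap K$,
$$\sum_{\gamma\in T}Q_N[\gamma X\cap XF]\leq c_K\sum_{x\in X}Q_N(x)\,\#(XF\cap Kx)\leq c_K\,r\,\#F\,Q_N[X].$$
In the limit we get $\#T\leq2c_K\,r\,\#F\,d(X)/\alpha(X)$.
\end{proof}

\subsection{Overlapping Translates}
For $X$ translation bounded and $\epsilon>0$ define the symmetric set
$$S_\epsilon=\{xy^{-1}:x,y\in X,\ d(x^{-1}X\cap y^{-1}X)\geq\epsilon\}.$$
The next proposition is the main step of the paper. In $\R^n$ one proves Lagarias' theorem by showing that every relevant offset $\delta$ makes $R\cap(R+\delta)$ large, and that few $\delta$ in a compact set can do so; see \cite{LO}. We use the sets $R\cap R\delta$ in the same spirit.

\begin{proposition}\label{P:tight}
Let $X$ be ample, with $R=X^{-1}X$ translation bounded. Then $S_\epsilon$ is $X$-tight for every $\epsilon>0$.
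\end{proposition}

\begin{proof}
Let $\eta>0$ and let $C$ be as in Proposition \ref{P:product}. By Lemma \ref{L:near} there is a compact set $K$ with
\begin{equation}\label{E:K}
d^*(y^{-1}X\setminus x^{-1}XK)\leq\eta/2\qquad\text{for all }x,y\in X.
\end{equation}
For $\delta\in K$ put $E_\delta=R\cap R\delta$. A point of $R$ lies in at most $\|R\|_{K^{-1}}$ of these sets, so
$$\sum_{\delta\in K}d(E_\delta)\leq\|R\|_{K^{-1}}\,d(R)<\infty.$$
Choose a finite set $F\subset K$ such that
\begin{equation}\label{E:F}
\sum_{\delta\in K\setminus F}d(E_\delta)\leq\frac{\epsilon\eta}{2C}.
\end{equation}

Now take $\gamma=xy^{-1}\in S_\epsilon$, with $x,y$ as in the definition of $S_\epsilon$. Write
$$P=x^{-1}X,\qquad P'=y^{-1}X,\qquad A=P\cap P',\qquad B_\delta=P'\cap P\delta.$$
Then $A\subset R$ and $d(A)\geq\epsilon$. Moreover $A^{-1}B_\delta\subset P'^{-1}P'\cap P^{-1}P\delta=E_\delta$. Proposition \ref{P:product} therefore gives
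\begin{equation}\label{E:two}
\sup_m u_m[B_\delta]\leq\frac C\epsilon\,d(E_\delta)\qquad\text{and}\qquad d^*(B_\delta)\leq\frac C\epsilon\,d(E_\delta).
\end{equation}

Let $B=\bigcup_{\delta\in K\setminus F}B_\delta$; only countably many $B_\delta$ are non-empty. As $d$ is only finitely additive, we need both halves of \eqref{E:two} to estimate $d^*(B)$. Fix $g\in G$. By the first half,
$$Q_N[gB_\delta]\leq c(g)\,C\epsilon^{-1}d(E_\delta).$$
This bound is summable over $\delta$ and independent of $N$, so the limit along $\omega$ commutes with the sum over $\delta$. The second half and \eqref{E:F} then yield
$$d(gB)\leq\sum_{\delta\in K\setminus F}d(gB_\delta)\leq\frac C\epsilon\sum_{\delta\in K\setminus F}d(E_\delta)\leq\frac\eta2.$$
Thus $d^*(B)\leq\eta/2$. Finally $P'\setminus PF\subset(P'\setminus PK)\cup B$, and \eqref{E:K} gives
$$d^*(\gamma X\setminus XF)=d^*(P'\setminus PF)\leq\eta.$$
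The set $F$ was chosen before $\gamma$, so $S_\epsilon$ is $X$-tight.
\end{proof}

\section{Approximate Lattices and Arithmeticity}

\subsection{Construction of the Approximate Lattice}
Call $F\subset X$ \emph{$\epsilon$-separated} if $d(x^{-1}X\cap y^{-1}X)<\epsilon$ for all distinct $x,y\in F$.

\begin{proposition}\label{P:lattice}
Let $X$ be ample, with $R=X^{-1}X$ translation bounded. For all small enough $\epsilon>0$, the set $\Lambda=S_\epsilon^2$ is an approximate lattice, and there is a finite $\epsilon$-separated set $F\subset X$ with $X\subset\Lambda F$.
\end{proposition}

\begin{proof}
The group $G$ is unimodular by Lemma \ref{L:unimod}. Let $\alpha=\alpha(X)$, let $n$ be an integer with $n\alpha\geq d(R)+\alpha$, and take $\epsilon\leq\alpha/n^2$. Write $S=S_\epsilon$ and note that $e\in S$.

For any subsets $P_1,\ldots,P_n$ of $R$,
\begin{equation}\label{E:ie}
\sum_i\mathbf{1}_{P_i}\leq\mathbf{1}_R+\sum_{i<j}\mathbf{1}_{P_i\cap P_j}.
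\end{equation}
If $\{x_1,\ldots,x_n\}$ were $\epsilon$-separated of size $n$, then \eqref{E:ie} with $P_i=x_i^{-1}X$ would give $n\alpha\leq d(R)+\alpha/2$, which is false. So there is a maximal $\epsilon$-separated set $F$, and it is finite. By maximality $X\subset SF\subset\Lambda F$. Lemma \ref{L:basic}(1) now shows that
$$d(gS)\geq\alpha':=\alpha\Big/\sum_{f\in F}c(f)\qquad\text{for all }g\in G.$$

By Proposition \ref{P:tight} and Lemma \ref{L:locfin}, all powers of $S$ are locally finite, hence uniformly discrete. Suppose that $T\subset S^4$ is such that the sets $tS$, $t\in T$, are pairwise disjoint. Then $\#T\leq d(S^5)/\alpha'$. For a maximal such $T$ we have $S^4\subset TS^2$, as in Ruzsa's covering lemma. So $\Lambda$ is an approximate subgroup. It has finite co-volume by Lemma \ref{L:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If (2) holds, then $X^{-1}X\subset F^{-1}\Lambda^2F$, which is translation bounded.

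Assume (1), and carry out our constructions with the given $V$. By Lemma \ref{L:covol}, $G$ is unimodular and $X$ is ample. Proposition \ref{P:lattice} provides $\Lambda\subset(XX^{-1})^2$ and $F$. Since $X^{-1}\Lambda\subset F^{-1}\Lambda^2$ is translation bounded, Lemma \ref{L:comm} provides $F'$.

It remains to bound $\#F$. Let $R=X^{-1}X$, $\rho=\|R\|/|V|$ and $n=\lfloor\rho|\cF|\rfloor+1$. Choose a compact set $K\subset\cF$ such that $\kappa:=1-\rho|\cF\setminus K|$ satisfies $n\kappa>\rho|\cF|$. Suppose that $\{x_1,\ldots,x_n\}$ is $\epsilon$-separated of size $n$, and put $P_i=x_i^{-1}X$. Since $P_i\cF=G$, we have $\int_\cF Q_N[P_ik]\,dk\geq1$. By \eqref{E:right} it follows that $\int_KQ_N[P_ik]\,dk\geq\kappa$. Summing over $i$ and using \eqref{E:ie} and \eqref{E:right}, we get
$$n\kappa\leq\rho|K|+c_K|K|\sum_{i<j}Q_N[P_i\cap P_j].$$
In the limit, $n\kappa\leq\rho|\cF|+n^2c_K|K|\epsilon$. This fails for small $\epsilon$. For such $\epsilon$, the set $F$ of Proposition \ref{P:lattice} has at most $n-1\leq\rho|\cF|$ elements.
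\end{proof}

\subsection{Arithmeticity}
We use the following result.

\begin{theorem*}[Hrushovski {\cite[Thm 7.4]{Hru}}]
In a finite product of non-compact adjoint simple groups over local fields of characteristic $0$, every approximate lattice is commensurable to a product of lattices and arithmetic approximate lattices of subproducts.
\end{theorem*}

\begin{proof}[Proof of Theorem \ref{T:arith}]
Theorem \ref{T:main} gives an approximate lattice $\Lambda_0$ such that each of $X$ and $\Lambda_0$ is covered by finitely many right translates of the other. Hrushovski's theorem gives a product $\Lambda$ of the required form that is commensurable to $\Lambda_0$. As $\Lambda$ and $\Lambda_0$ are symmetric, each is covered by finitely many right translates of the other. Combine these coverings.
\end{proof}

By Lemma \ref{L:stat} and Proposition \ref{P:lattice}, the same argument gives the inclusion $X\subset\Lambda F$ for almost every $X$, under any proper invariant measure carried by sets with $X^{-1}X$ uniformly discrete.

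\section{Invariant Measures and Model Sets}

\subsection{The Internal Group}
We first construct the group $H$. Transverse measures such as the measure $m$ below are studied in \cite{BHK}, and they are combined in \cite{M3} with the Massicot--Wagner argument. We use a semi-group of operators instead, which gives the optimal exponent.

\begin{proposition}\label{P:internal}
Let $G$ be unimodular. Let $\Sigma\ni e$ be symmetric with all its powers locally finite, and let $R'\subset\Sigma$ be symmetric. Suppose that some proper invariant probability measure $\nu'$ on $\cC(G)$ satisfies $X^{-1}X\subset R'$ almost surely. Then there are a locally compact second countable group $H$, a homomorphism $\tau:\langle\Sigma\rangle\to H$ with dense image, and a neighbourhood $U$ of the identity in $H$, such that $\tau(\Sigma)$ is relatively compact and $\tau^{-1}(U)\subset R'^2$.
\end{proposition}

\begin{proof}
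\emph{A unitary representation.} The group $\Gamma=\langle\Sigma\rangle$ is countable. Put
$$Y=\{X\in\cC(G):e\in X,\ X^{-1}X\subset R'\},\qquad Z=\Gamma Y.$$
Note that $\gamma Y\cap Y\neq\emptyset$ implies $\gamma\in R'$. For Borel sets $A\subset Z$ and $B\subset G$ let
$$I(A,B)=\int\#\{g\in B:g^{-1}X\in A\}\,d\nu'(X).$$
If $A\subset\Sigma^nY$, the elements $g$ counted here lie in $X\Sigma^n$, which is contained in a left translate of the translation bounded set $\Sigma^{n+1}$. So $I(A,\cdot)$ is a left-invariant Radon measure. It follows that $I(A,B)=m(A)|B|$ for a measure $m$ on $Z$ with $m(\Sigma^nY)<\infty$ for all $n$. We have $m(Y)>0$ because $\nu'$ is proper. Also $I(\gamma A,B)=I(A,B\gamma)$, so $m$ is $\Gamma$-invariant by unimodularity. Let $\pi$ be the associated representation of $\Gamma$ on $L^2(Z,m)$, and let $\xi=\mathbf{1}_Y$.

\emph{A semi-group.} Let $\cS_n$ and $\mathcal{R}$ be the closures of $\pi(\Sigma^n)$ and $\pi(R')$ in the weak operator topology. They are compact sets of contractions. Multiplication is separately continuous, so $\cS=\bigcup_n\cS_n$ is a semi-group, and it is stable under adjoints. Every $T\in\cS$ has two properties.
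\begin{enumerate}
\item[(a)] $T\xi\neq0$. Indeed, if $T\in\cS_n$, then $\langle T\xi,\mathbf{1}_{\Sigma^nY}\rangle=m(Y)$, because this holds on $\pi(\Sigma^n)$.
\item[(b)] If $\langle T\xi,\xi\rangle\neq0$, then $T\in\mathcal{R}$. Indeed, $\langle\pi(\gamma)\xi,\xi\rangle=m(\gamma Y\cap Y)$ vanishes for $\gamma\notin R'$.
\end{enumerate}
For $T\in\cS$ and $k\geq1$, we can write $(T^*T)^k=T_k^*T_k$ with $T_k\in\cS$. By (a) and (b), $(T^*T)^k\in\mathcal{R}$. These operators converge strongly to the orthogonal projection $P_T$ onto $\{v:\|Tv\|=\|v\|\}$, and so $P_T\in\mathcal{R}$.

\emph{The smallest projection.} In particular, every orthogonal projection in $\cS$ lies in $\mathcal{R}$. If $P_1,P_2\in\cS$ are orthogonal projections, then $P_{P_1P_2}$ is the projection onto the intersection of their ranges. So the orthogonal projections in $\cS$ form a decreasing net. Its strong limit $P$ belongs to $\mathcal{R}$ and is the smallest of them. By minimality $P$ commutes with $\pi(\Gamma)$, hence with $\cS$. Since $P\leq P_T$ and $P\leq P_{T^*}$, every $T\in\cS$ restricts to a unitary operator on the range $\mathcal{K}$ of $P$.

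\emph{The group.} Let $H=\{T|_{\mathcal{K}}:T\in\cS\}$. This is a subgroup of the unitary group of the separable space $\mathcal{K}$, so it is a second countable topological group for the weak operator topology. The homomorphism $\tau(\gamma)=\pi(\gamma)|_{\mathcal{K}}$ has dense image, and $\tau(\Sigma)$ lies in the compact set $\cS_1|_{\mathcal{K}}$. By (a), the vector $\zeta=P\xi$ is non-zero. Thus
$$U=\{h\in H:\langle h\zeta,\zeta\rangle\neq0\}$$
is an open neighbourhood of the identity.

If $T|_{\mathcal{K}}\in U$, then $\langle TP\xi,\xi\rangle\neq0$, and $TP\in\mathcal{R}$ by (b). So $U$ is contained in the compact set $\mathcal{R}|_{\mathcal{K}}$, and $H$ is locally compact. Finally, suppose that $\tau(\gamma)\in U$. Then $\langle\pi(\gamma)P\xi,\xi\rangle\neq0$. As $P\in\mathcal{R}$, there is $r\in R'$ with $\langle\pi(\gamma r)\xi,\xi\rangle\neq0$. Hence $\gamma r\in R'$ and $\gamma\in R'^2$.
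\end{proof}

\subsection{Model Sets}

\begin{proof}[Proof of Theorem \ref{T:model}]
By Lemma \ref{L:stat} there is a uniformly ample family $\mathcal{U}$, stable under left translations, which contains almost every $X$. We may assume that $X^{-1}X\subset R$ for all $X\in\mathcal{U}$. By Lemma \ref{L:unimod}, $G$ is unimodular. By ergodicity we can choose $X_0\in\mathcal{U}$ whose orbit is dense in $\supp\nu$. Proposition \ref{P:lattice} gives an approximate lattice $\Lambda_0$ and a finite set $F_0$ with $X_0\subset\Lambda_0F_0$. Consider the following property of a closed set $X$:
\begin{equation}\label{E:star}
\text{for every }x\in X\text{ there is }f\in F_0\text{ with }x^{-1}X\subset f^{-1}\Lambda_0^2F_0.
\end{equation}
It holds for $X_0$, and it is preserved by left translations and by Chabauty limits. So it holds on $\supp\nu$.

Hence there is $f_0\in F_0$ such that, with $\Lambda=f_0^{-1}\Lambda_0^2f_0$ and $F_1=f_0^{-1}F_0$, the set
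$$X'=\{x\in X:x^{-1}X\subset\Lambda F_1\}$$
is non-empty with positive probability. By ergodicity it is non-empty almost surely. The map $X\mapsto X'$ is equivariant, and it is Borel because its defining condition is closed in $(x,X)$. It therefore pushes $\nu$ to a proper invariant measure $\nu'$. Put
$$R'=\bigcup_{X\in\mathcal{U}}X'^{-1}X'\subset R,\qquad \Sigma=R'\cup\Lambda,\qquad\mathcal{P}=\{x^{-1}X:X\in\mathcal{U},\ x\in X'\}.$$

We claim that $\Sigma$ is $P_0$-tight for any fixed $P_0\in\mathcal{P}$. For $P,P'\in\mathcal{P}$ and $\lambda\in\Lambda$, the set $P^{-1}\lambda P'$ lies in the locally finite set $D=F_1^{-1}\Lambda^3F_1$. So $\lambda P'\cap PK\subset P(D\cap K)$ for every compact $K$. By Lemma \ref{L:near}, the collection of all pairs $(\lambda P',P)$ is tight. In particular $\Lambda$ is $P_0$-tight. If $\gamma\in R'$, then $\gamma P'=P$ for some $P,P'\in\mathcal{P}$. Composing $(\gamma P_0,\gamma P')$ with $(P,P_0)$ by Lemma \ref{L:compose} shows that $R'$ is $P_0$-tight. This proves the claim.

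By Lemma \ref{L:locfin}, all powers of $\Sigma$ are locally finite. Let $H$, $\tau$ and $U$ be given by Proposition \ref{P:internal}. Choose a compact symmetric neighbourhood $W\subset U$ of the identity, and put $M=\tau^{-1}(W)\subset R^2$. As $M\subset\Sigma^2$ is locally finite, the graph $\Gamma_\tau$ of $\tau$ is discrete in $G\times H$.

Let $\Lambda\cF=G$ with $|\cF|<\infty$. Given $(g,h)\in G\times H$, choose first $\gamma$ with $\tau(\gamma)^{-1}h\in W$, and then $\lambda\in\Lambda$ with $\gamma^{-1}g\in\lambda\cF$. We find
$$(g,h)\in(\gamma\lambda,\tau(\gamma\lambda))\cdot\big(\cF\times\overline{\tau(\Lambda)}W\big).$$
The last set has finite Haar measure. So $\Gamma_\tau$ is a lattice and $M$ is a model set.

Since $\tau(\Lambda)$ is relatively compact and $\tau$ has dense image, $\Lambda\subset MF_2$ for a finite set $F_2$. By \eqref{E:star}, every $X\in\supp\nu$ lies in a left translate of $\Lambda F_1\subset MF_2F_1$.
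\end{proof}

\begin{proof}[Proof of Corollary \ref{C:four}]
Apply Theorem \ref{T:model} to an ergodic component of the given measure, with $R=\Lambda^2$. This gives a model set $M\subset\Lambda^4$, which is covered by finitely many translates of $\Lambda$. Conversely, $M$ has finite co-volume and $M^{-1}\Lambda\subset\Lambda^5$, so Lemma \ref{L:comm} covers $\Lambda$ by finitely many translates of $M$.
\end{proof}

\section{Further Discussion}\label{S:disc}

\subsection{The finite set is needed}
Let $K=(\Z/2\Z)^{\Z}$ and $G=K\rtimes\langle s\rangle$, where $s$ is the shift. Let $t\in K$ vanish at the coordinate $0$ only, and put $t_n=s^{-n}ts^n$. The set $X=\langle s\rangle\cup\langle s\rangle t$ is relatively dense, and
$$X^{-1}X\cap s^nK=s^n\{e,t,t_n,t_nt\}.$$
Each of $t$, $t_n$ and $t_nt$ is either trivial or non-zero at one of the coordinates $0$ and $1$. So $X^{-1}X$ is uniformly discrete.

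Suppose that $X\subset F\Lambda$, with $F$ finite and $\Lambda$ an approximate lattice. Then there are $f,f'\in F$ such that $s^n\in f\Lambda$ and $s^nt\in f'\Lambda$ for infinitely many $n$. So $s^j$ and $ts^jt$ both lie in $\Lambda^2$ for infinitely many $j$. The locally finite set $\Lambda^4$ then contains infinitely many distinct elements $t_jt$ of the compact group $K$, which is absurd. Right translates are thus necessary in Theorem \ref{T:main}, even when $X^{-1}X$ is uniformly discrete.

\subsection{The exponent in Theorem \ref{T:model}}
K\v{r}\'{\i}\v{z} \cite{Kriz} constructed a set $A\subset\Z$ of positive upper density such that $R=A-A$ contains no set $B-B$ with $B$ relatively dense. The orbit closure of $A$ carries a proper ergodic invariant measure, and each of its members satisfies $X-X\subset R$. Every model set in $\Z$ contains $B-B$ for a smaller model set $B$, which is relatively dense. So $R$ contains no model set.

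\subsection{What remains open}
Two refinements are not obtained here. First, \cite[Question 1]{M2} is worded with left translates $F\Lambda$, although the amenable theorem of \cite{M2} uses right translates, as we do. The example above rules out left translates in general. We do not know whether, in a simple group, uniform discreteness of $X^{-1}X$ allows one to change sides. Second, our proof bounds $\#F$, but not the number of translates of $\Lambda$ needed to cover $\Lambda^2$. For amenable groups a polynomial bound on that number is proved in \cite{M2}, and it would be interesting to have one for all $G$.

\end{document}
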